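\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{problem}[theorem]{Problem}
\numberwithin{equation}{section}

\newcommand{\F}{\mathbb{F}_p}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\DeclareMathOperator{\St}{St}

\title{The Schauder fixed point theorem in spaces with a mean\\ and the Schauder conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Motivated by the Schauder conjecture, we prove a fixed point theorem whose only hypotheses on the space are connectedness conditions and the existence of a continuous mean. It implies the conjecture: every continuous mapping of a nonempty convex subset of a Hausdorff linear topological space into a compact part of that set has a fixed point. It also gives the Kakutani theorem without local convexity, and the fixed point property of every locally connected continuum that admits a mean. The conjecture is often quoted as a consequence of Cauty's theorem on algebraic absolute neighborhood retracts. We show by a counterexample that this theorem is false: the finiteness of local homology which it asserts fails for convex sets over the rationals. The main point of the paper is that such finiteness does hold modulo $2$, because of the symmetry of the midpoint.
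\end{abstract}

\section*{Introduction and main results}

A space has the fixed point property (FPP) if each of its continuous selfmappings has a fixed point. Schauder \cite{Sch} established the FPP for compact convex sets in normed spaces, and asked in Problem 54 of the Scottish Book \cite{Mau} whether it holds in every Hausdorff linear topological space. The question matters in probability, since the topology of convergence in probability is usually not locally convex.

Guo, Wang, Xu, Yuan and Chen \cite{GWXYC} proved a Schauder theorem for random normed modules, where $L^0$--convex balls make up for the missing convex neighborhoods. Like many authors, they quote the conjecture itself as settled by Cauty and by Ennassik and Taoudi.

The present paper has two main results. Theorem \ref{main} is a fixed point theorem for spaces with a mean. It needs no linear structure, no metric and no local contractibility, and it contains the Schauder conjecture. Theorem \ref{counter} disproves the theorem on which Cauty's solution rests. The two proofs are independent of each other.

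Section \ref{s1} surveys the earlier work and states the results. Section \ref{s2} studies the local homology of a space with a mean; its central result is Theorem \ref{mobius}. Section \ref{s3} contains the proofs of Theorem \ref{main} and of its random counterpart, Corollary \ref{random}. Theorem \ref{counter} is proved in Section \ref{s4}, and Section \ref{s5} closes with some remarks and a problem.

\section{The Schauder conjecture. Prerequisites and statements}\label{s1}

\subsection{Earlier work on the FPP of a compact convex set}\label{ss11}

The conjecture was verified by Tychonoff \cite{Ty} for locally convex spaces and by Fan \cite{Fan} for spaces with a separating dual. Klee \cite{Kl} treated the admissible spaces, in which compact mappings can be approximated by finite--dimensional ones. Cauty \cite{Ca94} showed that a metrizable linear space need not be admissible.

Cauty announced a solution in 2001 \cite{Ca01}; see also \cite{Do}. He later reported an error in Lemma 3 of that paper \cite[Introduction]{Ca10}, and replaced the argument by his theory of algebraic absolute neighborhood retracts (ANRs) \cite{Ca05,Ca10}. A different proof was proposed by Ennassik and Taoudi \cite{ET}. It has since been called into question by Yu; see \cite[Section 7]{TMGC}.

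We recall the precise claim behind Cauty's second solution. A space $W$ is locally equiconnected if there are a neighborhood $U$ of the diagonal of $W\times W$ and a continuous $\lambda:U\times[0,1]\to W$ with $\lambda(x,y,0)=x$, $\lambda(x,y,1)=y$ and $\lambda(x,x,t)=x$. Every relatively open subset of a convex set is such a space. According to \cite[Th\'eor\`eme 3]{Ca10}, every metrizable locally equiconnected space is an algebraic ANR over an arbitrary unital ring $R$. By the Corollaire preceding that theorem, this implies:
\begin{itemize}
\item[$(*)$] if $R$ is noetherian and $W$ is metrizable and locally equiconnected, then every compact $Z\subset W$ has a neighborhood $O$ such that the image of $H_*(O;R)\to H_*(W;R)$, in total singular homology, is finitely generated.
\end{itemize}
The argument offered is the same for all rings, and in \cite{Ca12} the theory is applied with $R=\Q$. We return to $(*)$ in Subsection \ref{ss14}.

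\subsection{Cyclic means and spaces of Peano type}

Throughout, all spaces are Hausdorff, $p$ is a prime, and $\F$ is the field with $p$ elements. A continuum is a nonempty compact connected space, not necessarily metrizable.

\begin{definition}
A \emph{cyclic $p$--mean} on $X$ is a continuous mapping $m:X^p\to X$ such that
\[
m(x,\dots,x)=x,\qquad m(x_1,x_2,\dots,x_p)=m(x_2,\dots,x_p,x_1).
\]
\end{definition}

An $n$--mean in the sense of Aumann \cite{Au} is a continuous idempotent mapping $X^n\to X$ invariant under all permutations. If $p$ divides $n$, repeating each argument $n/p$ times turns it into a cyclic $p$--mean.

\begin{definition}
A nonempty space $X$ is of \emph{Peano type} if:
\begin{enumerate}[(P1)]
\item every compact subset of $X$ lies in a continuum contained in $X$;
\item for each $a\in X$ and each open $U\ni a$ there is an open $V$ with $a\in V\subset U$ such that every compact subset of $V$ lies in a continuum contained in $U$.
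\end{enumerate}
\end{definition}

\begin{example}\label{ex}
(1) A locally connected continuum is of Peano type: take for $V$ a connected open neighborhood of $a$ whose closure lies in $U$.

(2) A nonempty convex subset $C$ of a linear topological space is of Peano type. Take $V=C\cap(a+B)$, with $B$ a small balanced open neighborhood of $0$. If $D\subset V$ is nonempty and compact, the segments from $a$ to the points of $D$ form a continuum in $V$. The same construction gives (P1). The midpoint $(x+y)/2$ is a cyclic $2$--mean on $C$.
\end{example}

A compact space is \emph{$\F$--acyclic} if it has the \v Cech cohomology of a point over $\F$. A \emph{$p$--Vietoris mapping} is a closed continuous surjection whose fibers are compact and $\F$--acyclic.

\subsection{The Schauder fixed point theorem for a space with a cyclic mean}

Our first main result is stated as a coincidence theorem, so that it covers set--valued mappings as well.

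\begin{theorem}\label{main}
Let $X$ be a space of Peano type that admits a cyclic $p$--mean. Let $\pi:\Gamma\to X$ be a $p$--Vietoris mapping, and $g:\Gamma\to X$ a continuous mapping whose range lies in a compact subset of $X$. Then $\pi(y)=g(y)$ for some $y\in\Gamma$.
\end{theorem}

Taking for $\pi$ the identity, we obtain the Schauder conjecture from Example \ref{ex}(2), in its stronger form for compact mappings.

\begin{corollary}\label{schauder}
Let $C$ be a nonempty convex subset of a Hausdorff linear topological space. Every continuous $f:C\to C$ whose range lies in a compact subset of $C$ has a fixed point.
\end{corollary}

The theorems of Kakutani and of Eilenberg and Montgomery \cite{EM} extend in the same way.

\begin{corollary}
Let $C$ be as above and $K\subset C$ compact. Let $\Phi:C\to 2^K$ be upper semicontinuous with compact $\mathbb F_2$--acyclic values, for example with nonempty compact convex values. Then $x\in\Phi(x)$ for some $x\in C$.
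\end{corollary}

Indeed, the graph $\Gamma$ of $\Phi$ is closed in $C\times K$, so its projection to $C$ is a $2$--Vietoris mapping. Take for $g$ the other projection.

The next consequence concerns spaces that are not assumed to be locally equiconnected, and thus goes beyond what was claimed in \cite{Ca05,Ca10}.

\begin{corollary}\label{peano}
Every locally connected continuum that admits an $n$--mean for some $n\geq2$ has the FPP.
\end{corollary}

There is also a noncompact consequence in the spirit of \cite{GWXYC}. Let $(\Omega,\mathcal F,P)$ be a probability space and $M$ a compact metrizable space. Write $L^0(\mathcal F,M)$ for the set of equivalence classes of random elements of $M$. A selfmapping of this set is \emph{$\sigma$--stable} if it commutes with pasting along countable measurable partitions of $\Omega$. For subsets of normed spaces, the following is contained in \cite[Theorem 1.12]{GWXYC}.

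\begin{corollary}\label{random}
Let $M$ be a nonempty compact convex subset of a metrizable linear topological space. Every $\sigma$--stable selfmapping of $L^0(\mathcal F,M)$ that is continuous in probability has a fixed point.
\end{corollary}

Let us outline the proof of Theorem \ref{main} for a convex set. Its frame is classical. As in the work of Lefschetz, Begle \cite{Be} and Cauty \cite{Ca05}, one realizes the nerve of a fine cover by small chains and computes a trace. The obstacle is that filling a cycle enlarges its support, and there is no control on the number of dimensions in which cycles have to be filled.

The new step removes this obstacle modulo $2$. The unordered pairs of points of a circle form a M\"obius band, whose boundary is the diagonal. Now map a $q$--cycle generically to $\R^{q-1}$, so that the fibers are unions of circles. The M\"obius bands of the fibers should fit together into a chain modulo $2$ bounded by the cycle, and the midpoint carries this chain into the convex set. When $q$ is large, the fibers can be made small. Thus a single midpoint operation fills cycles of all large dimensions at once. Theorem \ref{mobius} is the exact form of this picture.

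\subsection{The failure of local finiteness over the rationals}\label{ss14}

Our second main result shows that the choice of coefficients in this argument is essential.

\begin{theorem}\label{counter}
There are a convex subset $C$ of a metrizable linear topological space, a relatively open set $W\subset C$ and a compact set $Z\subset W$ with the following property. For every neighborhood $O$ of $Z$ in $W$, the homomorphism $H_q(O;\Q)\to H_q(W;\Q)$ of singular homology is nonzero for infinitely many $q$.
\end{theorem}

Hence $(*)$ is false, and so is \cite[Th\'eor\`eme 3]{Ca10}, already for open subsets of convex sets. The derivation of the Schauder conjecture from that theorem is therefore not valid. We know of no earlier proof of Corollary \ref{schauder} apart from the three discussed in Subsection \ref{ss11}.

\section{Cyclic means and local homology}\label{s2}

In this section and the next, all coefficients are in $\F$. For a compact space $D$, let $\bar C^*(D)$ be its Alexander--Spanier complex. Thus $\bar C^q(D)$ consists of the functions $D^{q+1}\to\F$ modulo those vanishing near the diagonal. Its cohomology $H^*(D)$ is the \v Cech cohomology of $D$. We use its standard properties: continuity, tautness, the K\"unneth formula for compact spaces, and the Vietoris--Begle theorem; see \cite[Chapter 6]{Sp}.

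Let $S(D)$ be the linear dual of $\bar C^*(D)$. It is a chain complex, augmented by evaluation at the constant $1$, and each point of $D$ defines a $0$--chain. For compact $D\subset D'$, restriction of cochains is onto, so that $S(D)\subset S(D')$. For an arbitrary space $Y$ put
\[
S(Y)=\bigcup_{D\subset Y\text{ compact}}S(D),\qquad
H_q(Y)=H_q(S(Y))=\varinjlim_D\,\operatorname{Hom}(H^q(D),\F).
\]
This is the meaning of $H_q$ in Sections \ref{s2} and \ref{s3}; a tilde denotes reduced groups. Continuous mappings induce chain maps. If $\pi:\Gamma\to X$ is a $p$--Vietoris mapping and $D\subset X$ is compact, then $\pi^{-1}D$ is compact, and $H^*(D)\cong H^*(\pi^{-1}D)$ by the Vietoris--Begle theorem. Consequently $\pi$ induces isomorphisms
\begin{equation}\label{VB}
H_*(\pi^{-1}Y)\cong H_*(Y)\qquad\text{for all }Y\subset X.
\end{equation}

Let $G=\mathbb Z/p$ act on $D^p$ by cyclic permutations. The central result of this section is the following.

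\begin{theorem}\label{mobius}
Let $D$ be compact, let $\varphi:D\to\R^d$ be continuous, and put
\[
D_\varphi=\{(x_1,\dots,x_p)\in D^p:\varphi(x_1)=\dots=\varphi(x_p)\}.
\]
Then the diagonal mapping $\delta:D\to D_\varphi/G$ induces zero on $H^q$ for every $q>d$.
\end{theorem}

The proof combines an Euler class, as is usual in Borsuk--Ulam theory, with the construction of the Steenrod operations. We recall what is needed from \cite[Chapters VII and VIII]{SE}. Write $H_G^*(Y)=H^*(EG\times_GY)$. Each $H^k(BG)$ is one--dimensional; fix a generator $w_k$. Multiplication by $w_{(p-1)j}$ is injective on $H^*(BG)$ for each $j\geq0$. For a compact polyhedron $D$, consider the restriction to the diagonal,
\[
\operatorname{res}:H_G^*(D^p)\to H^*(BG)\otimes H^*(D).
\]
For $a\in H^j(D)$, let $\mathbf P(a)$ be the image under $\operatorname{res}$ of the external $p$th power of $a$. It has degree $pj$, it is additive in $a$, and:
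\begin{enumerate}[(S1)]
\item the image of $\operatorname{res}$ is spanned by the elements $w_k\mathbf P(a)$;
\item $\mathbf P(a)$ equals $w_{(p-1)j}\otimes a$ times a nonzero scalar, plus terms in $H^*(BG)\otimes H^{>j}(D)$.
\end{enumerate}
Here (S1) reflects the fact that the $H^*(BG)$--module $H_G^*(D^p)$ is generated by external powers and transfers, and that transfers restrict to zero on the diagonal.

\begin{lemma}\label{degree}
Let $D$ be a compact polyhedron and $0\neq a\in H^q(D)$. If $w_k\otimes a$ lies in the image of $\operatorname{res}$, then $k\geq(p-1)q$.
\end{lemma}

\begin{proof}
By (S1) and additivity, $w_k\otimes a=\sum_jw_{k_j}\mathbf P(a_j)$, where $a_j\in H^j(D)$ and $k_j=k+q-pj\geq0$. Let $j$ be the least index with $a_j\neq0$. By (S2), the sum has a nonzero component in $H^*(BG)\otimes H^j(D)$. Hence $j=q$, and $k-(p-1)q=k_q\geq0$.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{mobius}}]
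Embed $D$ in a product of compact intervals, with the components of $\varphi$ among the coordinates. Then $D$ is an inverse limit of compact polyhedra $D_\alpha$ lying in finite subproducts that include these coordinates, the bonding maps being projections. Since $D_\varphi/G=\varprojlim (D_\alpha)_\varphi/G$, continuity of cohomology allows us to assume that $D$ is a compact polyhedron.

Let $E$ be the quotient of $(\R^d)^p$ by its diagonal. It is a representation of $G$ of dimension $(p-1)d$ without nonzero fixed vectors. It has a Thom class $\tau\in H_G^{(p-1)d}(E,E\setminus\{0\})$ modulo $p$. Its Euler class, the restriction of $\tau$ to the origin, is a product of Euler classes of nontrivial irreducible representations, and so is nonzero. We scale $\tau$ so that this class is $w_{(p-1)d}$. The mapping $\varphi^p$ induces an equivariant mapping $\psi:D^p\to E$ with zero set $D_\varphi$.

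Let $c\in H^q(D_\varphi/G)$. By tautness, $c$ extends to $O/G$ for some invariant open neighborhood $O$ of $D_\varphi$ in $D^p$. Let $\tilde c\in H_G^q(O)$ be the pullback of the extension. By excision,
\[
\psi^*\tau\smile\tilde c\ \in\ H_G^*(O,O\setminus D_\varphi)=H_G^*(D^p,D^p\setminus D_\varphi),
\]
so this product determines a class in $H_G^*(D^p)$. On the diagonal, $\psi$ vanishes and $\tilde c$ restricts to $1\otimes\delta^*c$. Therefore $w_{(p-1)d}\otimes\delta^*c$ lies in the image of $\operatorname{res}$. If $\delta^*c\neq0$, Lemma \ref{degree} gives $d\geq q$.
\end{proof}

For the rest of this section, $X$ is a space of Peano type with a cyclic $p$--mean $m$, and $K\subset X$ is compact. A \emph{$K$--cover} is a finite family of open subsets of $X$ that covers $K$. For such a family $\cU$, let $\St(A,\cU)$ be the union of the members that meet $A$. The next lemma takes care of high dimensions.

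\begin{lemma}\label{high}
For every $K$--cover $\cU$ there is a $K$--cover $\cV$ with the following property. For every $A\subset K$ we have $\St(A,\cV)\subset\St(A,\cU)$, and this inclusion induces zero on $H_q$ for all $q>\operatorname{card}\cV$.
\end{lemma}

\begin{proof}
By continuity of $m$ and compactness of $K$, choose $\cV$ so that for each $V\in\cV$ the set $m(V^p)$ lies in some $U_V\in\cU$. Then $V\subset U_V$, which gives the inclusion.

Let $D\subset\St(A,\cV)$ be compact, and let $V_1,\dots,V_d$ be the members of $\cV$ that meet $A$. Take a partition of unity $\varphi=(\varphi_1,\dots,\varphi_d)$ on $D$ subordinate to them. Every tuple in $D_\varphi$ lies in some $V_i^p$, so $m(D_\varphi)\subset\St(A,\cU)$. As $m$ is cyclic and idempotent, the inclusion of $D$ factors as
\[
D\xrightarrow{\ \delta\ }D_\varphi/G\xrightarrow{\ m\ }\St(A,\cU).
\]
Theorem \ref{mobius} completes the proof.
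\end{proof}

In each fixed dimension we use a local version of the known argument that a mean forces acyclicity; compare Eckmann \cite{Ec} and Sigmon \cite{Si}.

\begin{lemma}\label{low}
We have $\tilde H_q(X)=0$ for all $q\geq0$. Moreover, for each $q\geq 0$, each $a\in X$ and each open $U\ni a$, there is an open $V$ with $a\in V\subset U$ such that $\tilde H_q(V)\to\tilde H_q(U)$ is zero.
\end{lemma}

\begin{proof}
Call an inclusion $V\subset U$ \emph{$q$--trivial} if every nonempty compact $D\subset V$ lies in a compact $D'\subset U$ such that $\tilde H^i(D')\to\tilde H^i(D)$ is zero for all $i\leq q$. Such an inclusion induces zero on $\tilde H_q$. By (P1) the inclusion $X\subset X$ is $0$--trivial, and so are the inclusions given by (P2). Both assertions thus follow by induction from the following claim: if $q\geq1$, the inclusion $V\subset V'$ is $(q-1)$--trivial, and $m((V')^p)\subset U$, then $V\subset U$ is $q$--trivial.

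Given $D\subset V$, take $D'\subset V'$ as in the definition and put $D''=m((D')^p)\supset D'$. Only degree $q$ has to be considered. Let $c\in H^q(D'')$, expand $m^*c\in H^q((D')^p)$ by the K\"unneth formula, and restrict it to $D^p$. Factors of degree $1,\dots,q-1$ become zero, and factors of degree $0$ become constants. Hence
\[
m^*c\,|_{D^p}=\sum_{k=1}^p\operatorname{pr}_k^*c_k,\qquad c_k\in H^q(D).
\]
Fix $b\in D$. Then $c_k$ is the pullback of $c$ under $x\mapsto m(b,\dots,x,\dots,b)$, with $x$ in the $k$th place. This mapping does not depend on $k$, so $c_1=\dots=c_p$. Restriction to the diagonal gives $c|_D=pc_1=0$.
\end{proof}

\section{Proofs of Theorem \ref{main} and Corollary \ref{random}}\label{s3}

Let $X,\pi,g$ be as in Theorem \ref{main}, and let $K\subset X$ be a compact set containing $g(\Gamma)$. We begin with three auxiliary lemmas.

\begin{lemma}\label{star}
\begin{enumerate}[(1)]
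\item If $A_i\subset K$ is closed and $O_i\supset A_i$ is open in $X$ for $i=1,\dots,k$, there is a $K$--cover $\cU$ with $\St(A_i,\cU)\subset O_i$ for all $i$.
\item Every $K$--cover $\cV$ has a star refinement, that is, a $K$--cover $\cU$ such that each set $\St(\{a\},\cU)$, $a\in K$, lies in a member of $\cV$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), take all the sets $G_1\cap\dots\cap G_k$ with $G_i\in\{O_i,X\setminus A_i\}$. For (2), apply (1) to the members of $\cV$ and a closed shrinking of their traces on $K$.
\end{proof}

\begin{lemma}\label{extend}
Let $B'\subset B$ be chain complexes of vector spaces with $B'_q=B_q$ for $q\leq n$. Every chain map $\zeta:B'\to S$ that induces zero on $H_q$ for all $q\geq n$ extends to a chain map $B\to S$.
\end{lemma}

\begin{proof}
The complex $B/B'$ has a homogeneous basis made of cycles $\bar z$ and of pairs $\bar e,\partial\bar e$. Lift these to $z$ and $e,\partial e$. Put $\zeta(e)=\zeta(\partial e)=0$. Each $\partial z$ is a cycle of $B'$ of degree at least $n$, so we can choose $\zeta(z)$ with boundary $\zeta(\partial z)$.
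\end{proof}

We consider finite covers $(F_v)$ of $K$ by nonempty closed subsets. Such a cover is \emph{$\cW$--fine} if every $F_v$ lies in a member of $\cW$. Its nerve is denoted by $N$, the $n$--skeleton by $N^{(n)}$, and the complex of oriented simplicial chains by $C(N)$. For a simplex $\sigma$ of $N$, put $F_\sigma=\bigcup_{v\in\sigma}F_v$.

\begin{lemma}\label{skeleton}
For every $K$--cover $\cU$ and every $n\geq0$ there is a $K$--cover $\cW$ with the following property. For each $\cW$--fine closed cover there is an augmentation preserving chain map $\zeta:C(N^{(n)})\to S(\Gamma)$ such that, for each $\sigma\in N^{(n)}$, some $U\in\cU$ satisfies $F_\sigma\subset U$ and $\zeta(\sigma)\in S(\pi^{-1}U)$.
\end{lemma}

\begin{proof}
For $n=0$, take $\cW=\cU$ and send $v$ to a point of $\pi^{-1}F_v$.

Let $n\geq1$. By Lemma \ref{low} there is a $K$--cover $\cV$ such that each $V\in\cV$ lies in some $U\in\cU$ with $\tilde H_{n-1}(V)\to\tilde H_{n-1}(U)$ zero. Let $\cU'$ be a star refinement of $\cV$, and apply the induction hypothesis to $\cU'$ and $n-1$. Each member of $\cU'$ that meets $K$ lies in a member of $\cU$, so the requirement holds on $N^{(n-1)}$.

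Let $\sigma$ be an $n$--simplex and $a\in\bigcap_{v\in\sigma}F_v$. The members of $\cU'$ attached to the facets of $\sigma$ all contain $a$, so they lie in a single $V\in\cV$. Then $F_\sigma\subset V$, and $\zeta(\partial\sigma)$ is a reduced cycle in $S(\pi^{-1}V)$. By \eqref{VB} it bounds a chain in $S(\pi^{-1}U)$ for the corresponding $U$. Take this chain as $\zeta(\sigma)$.
\end{proof}

We now realize the whole nerve. The induction runs over the intersections of a coarse cover, so that the number of steps is fixed before the nerve is chosen.

\begin{proposition}\label{realize}
Let $A_1,\dots,A_k$ be closed subsets of $K$ whose interiors in $K$ cover $K$, and let $O_i\supset A_i$ be open in $X$. There are a finite closed cover $(F_v)$ of $K$ and an augmentation preserving chain map $\zeta:C(N)\to S(\Gamma)$ such that, for every $\sigma\in N$:
\begin{enumerate}[(1)]
\item $F_\sigma\subset A_i$ for some $i$;
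\item $\zeta(\sigma)\in S(\pi^{-1}O_i)$ whenever $F_\sigma\subset A_i$.
\end{enumerate}
\end{proposition}

\begin{proof}
List the nonempty subsets of $\{1,\dots,k\}$ as $I_1,\dots,I_h$ in order of nonincreasing cardinality, and put $A_I=\bigcap_{i\in I}A_i$. We make the following choices, in this order.
\begin{itemize}
\item By Lemma \ref{star}, take a $K$--cover $\cU_h$ with $\St(A_i,\cU_h)\subset O_i$ for all $i$.
\item For $l=h,\dots,1$, let $\cU_{l-1}$ be the cover given by Lemma \ref{high} for $\cU_l$.
\item Fix an integer $n$ larger than the cardinalities of all these covers.
\item Let $\cW$ be the cover given by Lemma \ref{skeleton} for $\cU_0$ and $n$.
\item Take a $\cW$--fine closed cover satisfying (1). For (1), it suffices that the cover also be fine for a star refinement of the $K$--cover $\{X\setminus\overline{K\setminus A_i}:1\leq i\leq k\}$.
\end{itemize}

Let $N_I$ be the subcomplex of those $\sigma$ with $F_\sigma\subset A_I$; thus $N_I\cap N_J=N_{I\cup J}$. Put
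\[
L_l=N^{(n)}\cup N_{I_1}\cup\dots\cup N_{I_l},\qquad S_l(I)=S\big(\pi^{-1}\St(A_I,\cU_l)\big).
\]
Then $L_h=N$ and $S_{l-1}(I)\subset S_l(I)$, and $S_l(I)\subset S_l(J)$ when $J\subset I$. We define $\zeta$ successively on $C(L_0),\dots,C(L_h)$ so that
\begin{equation}\label{inv}
\zeta\big(C(L_l\cap N_J)\big)\subset S_l(J)\qquad\text{for all nonempty }J.
\end{equation}
For $l=0$ this is provided by Lemma \ref{skeleton}.

Suppose that $\zeta$ is defined on $C(L_{l-1})$, and let $I=I_l$. The composition
\[
C(L_{l-1}\cap N_I)\xrightarrow{\ \zeta\ }S_{l-1}(I)\subset S_l(I)
\]
induces zero on $H_q$ for $q\geq n$, by Lemma \ref{high} and \eqref{VB}. Since $L_{l-1}\cap N_I$ contains the $n$--skeleton of $N_I$, Lemma \ref{extend} extends this composition to a chain map $C(N_I)\to S_l(I)$. This defines $\zeta$ on $C(L_l)$.

To verify \eqref{inv}, let $\sigma\in N_I\setminus L_{l-1}$ belong to $N_J$. Then $\sigma\in N_{I\cup J}$. If $I\cup J$ were larger than $I$, it would precede $I$ in the list, and $\sigma$ would belong to $L_{l-1}$. Hence $J\subset I$, and $\zeta(\sigma)\in S_l(I)\subset S_l(J)$.

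Finally, \eqref{inv} with $l=h$ and $J=\{i\}$ gives (2).
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{main}}]
Suppose that $\pi(y)\neq g(y)$ for all $y$. For $a\in K$, the compact set $g(\pi^{-1}a)$ does not contain $a$. Take disjoint open subsets $U\supset g(\pi^{-1}a)$ and $U'\ni a$ of $K$. As $\pi$ is closed, $O=X\setminus\pi(\Gamma\setminus g^{-1}U)$ is an open neighborhood of $a$, and $g(\pi^{-1}O)\subset U$. Choose a closed neighborhood $A\subset O\cap U'$ of $a$ in $K$. By compactness we obtain sets $A_i,O_i$ as in Proposition \ref{realize} with
\begin{equation}\label{disj}
g(\pi^{-1}O_i)\cap A_i=\emptyset\qquad(i=1,\dots,k).
\end{equation}
Let $(F_v)$, $N$ and $\zeta$ be given by that proposition.

For $x\in K$ choose a vertex $v(x)$ with $x\in F_{v(x)}$. To an oriented $q$--cochain $\alpha$ of $N$ associate the function
\[
(x_0,\dots,x_q)\mapsto\alpha\big(v(x_0),\dots,v(x_q)\big),
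\]
understood as $0$ if the vertices do not span a $q$--simplex. Each $x\in K$ has a neighborhood that meets only those $F_v$ which contain $x$. So near the diagonal the vertices always belong to a common simplex, and we obtain a cochain map into $\bar C^*(K)$. Its dual is an augmentation preserving chain map $r:S(K)\to C(N)$. If $Y\subset K$ misses $F_\sigma$, then $\sigma$ has coefficient zero in every chain of $r(S(Y))$.

Consider the endomorphism $\theta=r\circ g_\#\circ\zeta$ of the finite--dimensional complex $C(N)$. Given $\sigma$, choose $i$ with $F_\sigma\subset A_i$. Then $g_\#\zeta(\sigma)\in S(g(\pi^{-1}O_i))$, so by \eqref{disj} the coefficient of $\sigma$ in $\theta(\sigma)$ is zero. Thus $\theta$ has trace zero in every degree.

On the other hand, $\theta$ preserves the augmentation and factors through $S(\Gamma)$, which has the homology of a point by Lemma \ref{low} and \eqref{VB}. Hence $\theta_*$ has trace $1$ in degree $0$ and vanishes in positive degrees. The Hopf trace formula now gives $0=1$ in $\F$, a contradiction.
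\end{proof}

For Corollary \ref{random} we represent the mapping by a random operator, as Ponosov did for the stochastic Brouwer theorem; see the account in \cite{TMGC}.

\begin{proof}[\textbf{Proof of Corollary \ref{random}}]
Let $T$ be the mapping, $d$ a metric on $M$, and $\{x_i\}$ a countable dense subset of $M$. Choose a representative $t_i$ of $T(x_i)$. We claim that $x_i\mapsto t_i(\omega)$ is uniformly continuous for almost all $\omega$.

Otherwise there are $\varepsilon>0$, a set $A$ of positive probability and random indices $i_n,j_n$ such that $d(x_{i_n},x_{j_n})<1/n$ on $\Omega$ and $d(t_{i_n},t_{j_n})>\varepsilon$ on $A$. For a compact metric space $M$, every sequence in $L^0(\mathcal F,M)$ has a random subsequence that converges in probability; see \cite[Corollary 2.6]{GWXYC} and the paragraph before it. Along such a subsequence, $x_{i_n}$ and $x_{j_n}$ have a common limit. By $\sigma$--stability, their images under $T$ are the corresponding terms $t_{i_n}$ and $t_{j_n}$. This contradicts the continuity of $T$.

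Thus there is a mapping $t:\Omega\times M\to M$, measurable in $\omega$ and continuous in $x$, with $t(\cdot,x_i)=t_i$ almost surely. By $\sigma$--stability and continuity, $T(\xi)=t(\cdot,\xi(\cdot))$ for all $\xi$. The closed set of fixed points of $t(\omega,\cdot)$ is nonempty by Corollary \ref{schauder}. It meets a nonempty closed set $F$ exactly when $\inf_{x\in F}d(t(\omega,x),x)=0$, which is a measurable condition. The Kuratowski--Ryll-Nardzewski theorem gives a measurable selection, and its class is a fixed point of $T$.
\end{proof}

\section{Proof of Theorem \ref{counter}}\label{s4}

In this section all coefficients are rational. We construct a compact metric space $Z$ with nonzero \v Cech classes $c_i$ of unbounded degree. We then show that all the $c_i$ extend to one and the same neighborhood $W$ of $Z$ in a convex set. The extensions are produced by the following divisibility property.

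\begin{definition}
Let $s,t$ be cohomology classes of even degree on a space $Y$, and $k\geq1$. The pair $(s,t)$ has \emph{property $(D_k)$ on $Y$} if there are $\eta_0,\eta_1,\ldots\in H^*(Y)$ with
\[
\eta_0=t^k,\qquad s\eta_{i+1}=t\eta_i\quad(i\geq0).
\]
\end{definition}

One may think of $\eta_i$ as $t^k(t/s)^i$. Clearly $(D_1)$ implies $(D_k)$, and $(D_k)$ is preserved by pullback. It also descends along an $l$--sheeted covering: apply the transfer to the $\eta_i$ and divide by $l$.

\begin{lemma}\label{div}
Let $Y$ be an open subset of a simplicial complex.
\begin{enumerate}[(1)]
\item Suppose that $(s,t)$ has $(D_1)$ on $Y$. If $m_i\in H^*(Y)$ satisfy $m_0=0$ and $sm_{i+1}=tm_i$ for all $i\geq0$, then $t^2m_i=0$ for all $i$.
\item If $Y$ is covered by $n$ open sets on each of which $(s,t)$ has $(D_1)$, then $(s,t)$ has $(D_{3^n})$ on $Y$.
\end{enumerate}
\end{lemma}

\begin{proof}
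(1) Let $(\eta_i)$ witness $(D_1)$. We have $s\eta_am_{i+1}=t\eta_am_i=s\eta_{a+1}m_i$ and $s\eta_1=t^2$. Hence $t^2m_i=s\eta_1m_i=s\eta_{i+1}m_0=0$.

(2) For a $\Q[s,t]$--module $M$, define
\[
\Delta:\prod_{i\geq1}M\to\prod_{i\geq0}M,\qquad \Delta(m)_i=sm_{i+1}-tm_i,\quad\text{where }m_0=0.
\]
Call $M$ \emph{$k$--regular} if $t^k$ annihilates the kernel and the cokernel of $\Delta$. If $H^*(Y)$ is $k$--regular, then $(D_k)$ holds on $Y$, because $(t^{k+1},0,0,\dots)$ lies in the image of $\Delta$. Conversely, $(D_1)$ implies that $H^*(Y)$ is $2$--regular. For the kernel this is (1). For the cokernel, the sequence $m_i=\sum_{l<i}\eta_{i-l}b_l$ solves $\Delta(m)=t^2b$.

Let $M_1\to M_2\to M_3\to M_4\to M_5$ be exact, with $M_1,M_2,M_4,M_5$ all $k$--regular. Products preserve exactness, so the diagram chase of the five lemma applies to $\Delta$. The chase uses three of the four outer maps for the kernel, and three for the cokernel, each at the cost of a factor $t^k$. Hence $M_3$ is $3k$--regular.

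Now use induction on $n$ to show that $H^*(Y)$ is $3^n$--regular. The case $n=1$ is settled. Let $U$ be the union of the first $n-1$ sets, and $V$ the last set. Then $H^*(U)$ is $3^{n-1}$--regular, while $H^*(V)$ and $H^*(U\cap V)$ are $2$--regular. The Mayer--Vietoris sequence completes the step.
\end{proof}

We fix once and for all the integers
\[
N_0=2,\qquad N_j=16^{j+2}\ \ (j\geq1),\qquad k_j=3^{N_{j+1}}\ \ (j\geq0).
\]

\begin{lemma}\label{compactum}
There are a compact metrizable space $Z$ and \v Cech classes $s_j\in H^2(Z)$ and $y_{j,i}\in H^{2i+4}(Z)$, for $i,j\geq0$, with the following properties. Writing $t_j=y_{j,0}$, we have
\begin{align}
s_jy_{j,i+1}&=t_jy_{j,i}&&(i,j\geq0),\label{R1}\\
s_{j-1}t_j&=t_{j-1}s_j&&(j\geq1),\label{R2}\\
y_{j-1,2k_j-1}&=s_jt_j^{k_j}&&(j\geq1),\label{R3}
\end{align}
and $c_i:=t_0^{k_0+1}y_{0,i}\neq0$ for every $i\geq0$.
\end{lemma}

\begin{proof}
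First regard the $s_j$ and $y_{j,i}$ as variables of the indicated degrees. The relations are homogeneous. Let $\Lambda$ be the $\Q$--algebra with basis $\varepsilon^au^n$, where $a\in\Q\cap[0,k_0+2]$ and $n=0,1,\dots$. Exponents add under multiplication, and a product is zero if the exponent of $\varepsilon$ exceeds $k_0+2$. Put $a_0=1$ and $a_j=a_{j-1}/(k_j+1)$. Define a homomorphism $h$ from the polynomial ring to $\Lambda$ by
\[
h(s_j)=\varepsilon^{a_j}u,\qquad h(y_{j,i})=\varepsilon^{a_j}u^{i+2}.
\]
It respects \eqref{R1}--\eqref{R3}, it sends every variable to a nilpotent element, and $h(c_i)\neq0$.

For a variable $x$ of degree $2e$, choose $\nu$ with $h(x)^\nu=0$, and let $B_x=\mathbb{CP}^{e\nu-1}$. Identify $x$ with the $e$th power of the generator of $H^2(B_x)$. Then $H^*(B_x)$ is free over its subalgebra $\Q[x]/(x^\nu)$, with a basis containing $1$. Let $B$ be the product of all the $B_x$.

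Write each relation as $f=0$. Then $f$ is a class of positive even degree on a finite subproduct $B_f$ of $B$. There is a complex vector bundle $\xi_f$ over $B_f$ with rational total Chern class $1+\lambda f$, for some positive integer $\lambda$. Indeed, the reduced Chern character corresponding to $1+\lambda f$ is a finite sum $\sum_{l\geq1}\alpha_l\lambda^lf^l$, with rational $\alpha_l$ independent of $\lambda$. The image of $\widetilde K(B_f)$ under the Chern character is a full lattice in $\tilde H^{\rm even}(B_f)$, so it contains this sum when $\lambda$ is sufficiently divisible.

Let $Z$ be the fiber product over $B$ of the pullbacks of the unitary frame bundles of all the $\xi_f$. It is compact and metrizable. Every $\xi_f$ becomes trivial on $Z$, so the relations hold in $H^*(Z)$.

The space $Z$ is the inverse limit of principal bundles $E'\to B'$, each involving finitely many variables and finitely many relations among them. It remains to show that $c_i\neq0$ in $H^*(E')$ whenever $B'$ includes $t_0$ and $y_{0,i}$. Let $\mathfrak a\subset H^*(B')$ be the ideal generated by the relations involved. Let $T\subset H^*(B')$ be the subalgebra generated by the variables; $h$ is well defined on $T$. By the freeness noted above, $\mathfrak a\cap T$ is the ideal of $T$ generated by the same relations. So $h$ vanishes on $\mathfrak a\cap T$, and $c_i\notin\mathfrak a$.

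The structure group of $E'$ is a product of unitary groups, and $B'$ is formal, being a product of projective spaces. By the Cartan--Chevalley model \cite[Chapter IX]{GHV}, after extending scalars to $\R$, the cohomology of $E'$ is that of the Koszul complex $H^*(B')\otimes\bigwedge(v_1,\dots,v_r)$, where the $dv_l$ are the Chern classes of the bundles. All these classes lie in $\mathfrak a$. Hence an element of $H^*(B')$ that is a boundary in this complex lies in $\mathfrak a$, and $c_i$ survives.
\end{proof}

Embed $Z$ in $\prod_{l\geq1}[0,2^{-l}]$ with the supremum metric, and let $B(y,\rho)$ denote an open ball in $Z$. Let $V_\rho$ be the nerve of the cover $(B(y,\rho))_{y\in Z}$. Its simplices are the nonempty finite subsets of $Z$ that lie in a ball of radius $\rho$, and $H^*(Z)=\varinjlim_{\rho\to0}H^*(V_\rho)$ as rings.

We can therefore choose $\rho_0>\rho_1>\cdots\to0$ such that the classes $s_l,y_{l,i}$ with $l\leq j$ and $i\leq2k_j$ have representatives on $V_{\rho_j}$ satisfying all those relations \eqref{R1}--\eqref{R3} that involve only them. We take the representatives compatible with restriction, and denote them by the same letters. Put $r_j=\rho_j/(4N_j)$.

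Now fix $i$, let $q$ be the degree of $c_i$, and fix $J\geq1$ with $2k_J\geq q$. Call a nonempty finite set $\sigma\subset Z$ \emph{thin} if, for each $j=0,\dots,J$, it does not contain $N_j$ points at mutual distances at least $2r_j$. The thin sets form a simplicial complex $Y$. Let $Y_j$ be the $(q+1)$--skeleton of $Y\cap V_{\rho_j}$, so that $Y_J\subset\dots\subset Y_0$. A thin set has diameter less than $2r_0$, so $Y_0$ is the $(q+1)$--skeleton of $Y$.

\begin{lemma}\label{cluster}
Let $1\leq j\leq J$, and let $s,t$ be classes of even degree on $Y_{j-1}$. If $(s,t)$ has $(D_1)$ on $Y_j$, then it has $(D_{k_{j-1}})$ on $Y_{j-1}$.
\end{lemma}

\begin{proof}
For a simplex $\tau$ of $Y_{j-1}$, join two points of $\tau$ by an edge when their distance is less than $2r_j$. Call the components of this graph the \emph{clusters} of $\tau$. By thinness there are fewer than $N_j$ clusters. On a shortest path in the graph, the points in even positions are at mutual distances at least $2r_j$, so the path has fewer than $2N_j$ edges. Hence a cluster has diameter less than $4N_jr_j=\rho_j$, and it is a simplex of $Y_j$.

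We identify a poset with its order complex, and $Y_{j-1}$ with its poset of simplices. Let $\mathcal I$ be the set of pairs $(\sigma,\tau)$ of simplices of $Y_{j-1}$ with $\sigma\subset\tau$. Order it by
\[
(\sigma,\tau)\leq(\sigma',\tau')\iff\sigma'\subset\sigma\subset\tau\subset\tau'.
\]
The projection $(\sigma,\tau)\mapsto\tau$ is a homotopy equivalence $\mathcal I\to Y_{j-1}$ by Quillen's fiber lemma \cite[Proposition 1.6]{Qu}. Indeed, the subposet defined by $\tau\subset\tau_0$ is contracted by $(\sigma,\tau)\leq(\sigma,\tau_0)\geq(\tau_0,\tau_0)$.

Let $\kappa(\sigma,\tau)$ be the set of clusters of $\tau$ that meet $\sigma$. For $1\leq l<N_j$, let $\mathcal I_l$ be the subposet on which this set has $l$ elements. If $(\sigma,\tau)\leq(\sigma',\tau')$, we have
\[
\kappa(\sigma,\tau)\supset\kappa(\sigma',\tau)\twoheadrightarrow\kappa(\sigma',\tau'),
\]
where the surjection sends a cluster of $\tau$ to the cluster of $\tau'$ containing it. If both pairs lie in $\mathcal I_l$, the inclusion is an equality and the surjection is a bijection.

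Consequently the triples $(\sigma,\tau,\gamma)$ with $(\sigma,\tau)\in\mathcal I_l$ and $\gamma\in\kappa(\sigma,\tau)$, ordered by requiring also $\gamma\subset\gamma'$, form an $l$--sheeted covering of $\mathcal I_l$. The two order preserving maps from this covering to $Y_{j-1}$ given by $\tau$ and by $\gamma$ are homotopic, since $\gamma\subset\tau$. The second takes values in $Y_j$. So $(D_1)$ holds on the covering, and by transfer it holds on $\mathcal I_l$.

The points of $\mathcal I$ with a positive barycentric coordinate at some vertex of $\mathcal I_l$ form an open set that deformation retracts onto $\mathcal I_l$. These fewer than $N_j$ open sets cover $\mathcal I$. Since $k_{j-1}=3^{N_j}$, Lemma \ref{div}(2) gives the result.
\end{proof}

\begin{lemma}\label{ext}
There is a class $\tilde c\in H^q(Y)$ whose restriction to $Y_J$ equals that of $c_i$.
\end{lemma}

\begin{proof}
For $l\leq J$, the class $y_{l,2k_J}$ vanishes on $Y_J$, because its degree exceeds $q+1$. So by \eqref{R1} the sequence $y_{l,0},\dots,y_{l,2k_J}$, continued by zeros, witnesses $(D_1)$ for $(s_l,t_l)$ on $Y_J$.

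We show by downward induction on $j$ that $(s_j,t_j)$ has $(D_{k_j})$ on $Y_j$. The case $j=J$ has just been seen. Suppose that $j\geq1$ and that $(\eta_n)$ witnesses the assertion for $j$. By \eqref{R3} we may form on $Y_j$ the sequence
\[
y_{j-1,0},\ y_{j-1,1},\ \dots,\ y_{j-1,2k_j-1}=s_j\eta_0,\ s_j\eta_1,\ s_j\eta_2,\ \dots
\]
By \eqref{R2}, $s_{j-1}(s_j\eta_{n+1})=s_{j-1}t_j\eta_n=t_{j-1}(s_j\eta_n)$. Together with \eqref{R1}, this shows that the sequence witnesses $(D_1)$ for $(s_{j-1},t_{j-1})$ on $Y_j$. Lemma \ref{cluster} gives the assertion for $j-1$.

Now let $(\eta_n)$ witness $(D_{k_0})$ for $(s_0,t_0)$ on $Y_0$. Apply Lemma \ref{div}(1) on $Y_J$ to $m_n=\eta_n-t_0^{k_0-1}y_{0,n}$, with the $y_{0,n}$ continued by zeros. We obtain
\[
t_0^2\eta_i=t_0^{k_0+1}y_{0,i}=c_i\qquad\text{on }Y_J.
\]
Take for $\tilde c$ the component of $t_0^2\eta_i$ in $H^q(Y_0)=H^q(Y)$.
\end{proof}

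It remains to choose a linear topology whose neighborhoods detect thin sets. As in \cite{Ca94}, we use a fine metrizable topology on the free vector space over $Z$.

\begin{proof}[\textbf{Proof of Theorem \ref{counter}}]
For $j\geq0$ choose $n_j$ with $2^{-n_j}\leq r_j/2$. For $\theta\in[0,1]$, let $\mathcal P_j(\theta)$ be the finite partition of $Z$ according to the values of the integers $\lfloor\theta+2x_l/r_j\rfloor$, $l\leq n_j$. Its cells have diameter less than $r_j$. Each given point of $Z$ is interior to its cell for all but finitely many $\theta$.

On the vector space of finitely supported real measures on $Z$, put
\[
\|\mu\|=\sum_{j\geq0}2^{-j}\int_0^1\sum_{A\in\mathcal P_j(\theta)}|\mu(A)|^{1/2}\,d\theta.
\]
This functional is finite, subadditive and positive for $\mu\neq0$, and $\|a\mu\|=|a|^{1/2}\|\mu\|$. So it defines a metrizable linear topology. Let $C$ be the convex set of probability measures in this space. The Dirac measures satisfy $\|\delta_x\|=2$, and $x\mapsto\delta_x$ is continuous by dominated convergence. We use it to identify $Z$ with a compact subset of $C$, and put
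\[
W=\{\mu\in C:\|\mu-\delta_x\|<1/2\text{ for some }x\in Z\}.
\]
These objects do not depend on $i$.

The function $\mu\mapsto\mu(U)$ is lower semicontinuous on $C$ for each open $U\subset Z$. To see this, given $\mu$, choose $j$ so that $B(x,r_j)\subset U$ for every atom $x$ of $\mu$ in $U$. If $\|\nu-\mu\|<2^{-j}\beta$, then $\sum_{A\in\mathcal P_j(\theta)}|\nu(A)-\mu(A)|<\beta^2$ for some $\theta$, and hence $\nu(U)>\mu(U)-\beta^2$.

With $i,q,J$ fixed as above, the sets
\[
W_y=\{\mu\in W:\mu(B(y,r_j))>1/N_j\text{ for }j=0,\dots,J\},\qquad y\in Z,
\]
are therefore open. We check that they cover $W$. Let $\|\mu-\delta_x\|<1/2$. For some $\theta_0$, the cell $A_0\in\mathcal P_0(\theta_0)$ containing $x$ has $\mu(A_0)>3/4$. Since $\|\mu\|<3$, for each $j\geq1$ there is $\theta_j$ with
\[
\sum_{A\in\mathcal P_j(\theta_j)}\mu(A)^{1/2}<3\cdot2^j.
\]
The cells of $\mathcal P_j(\theta_j)$ of mass at most $1/N_j$ thus have total mass at most $3\cdot2^jN_j^{-1/2}=\frac3{16}2^{-j}$. The sum of these bounds over $j\geq1$ is $3/16$. So some $y\in A_0$ avoids all these cells, and then $\mu\in W_y$.

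A probability measure cannot give mass greater than $1/N_j$ to each of $N_j$ disjoint balls. Hence the nerve of $(W_y)_{y\in Z}$ is a subcomplex of $Y$, and the class $\tilde c$ of Lemma \ref{ext} defines a \v Cech class in $H^q(W)$. The trace of this cover on $Z$ is $(B(y,r_J))_{y\in Z}$. Its nerve $V_{r_J}$ is contained in $Y\cap V_{\rho_J}$, so its $(q+1)$--skeleton lies in $Y_J$. Therefore our class restricts on $Z$ to $c_i\neq0$.

It follows that $H^q(W)\to H^q(O)$ is nonzero for every open $O$ with $Z\subset O\subset W$. The spaces $O$ and $W$ are metrizable and locally contractible, so their \v Cech and singular cohomologies agree naturally \cite[Section 6.9]{Sp}. By duality, the map $H_q(O;\Q)\to H_q(W;\Q)$ of singular homology is nonzero. For an arbitrary neighborhood, apply this to its interior. Finally, $q=4k_0+2i+8$ and $i\geq0$ was arbitrary.
\end{proof}

\section{Concluding remarks}\label{s5}

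Neither connectedness nor local connectedness can be omitted from Corollary \ref{peano}. A two--point space carries the mean $\max$. The dyadic solenoid is a compact connected group with the mean $(x+y)/2$, and its nontrivial translations have no fixed point.

Dobrowolski and Marciszewski \cite{DM} proved that a convex set with the FPP in a metrizable linear topological space is compact. Together with Corollary \ref{schauder}, this establishes the characterization quoted in \cite[Subsection 1.1]{GWXYC}: a nonempty convex subset of such a space has the FPP if and only if it is compact.

Our proof uses the symmetry of the mean in an essential way. An equiconnected space is one with a mapping $\lambda$ as in Subsection \ref{ss11} defined for all pairs of points, and no symmetry of $\lambda$ is required. An affirmative answer to the following question was deduced in \cite{Ca10} from the assertion disproved by Theorem \ref{counter}.

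\begin{problem}
Does every nonempty compact metrizable equiconnected space have the FPP?
\end{problem}

By Corollary \ref{peano} the answer is yes when $\lambda(x,y,\frac12)=\lambda(y,x,\frac12)$ for all $x$ and $y$. The results of this paper do not decide the general case.

\end{document}
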